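\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}

\newcommand{\mathdef}[1]{{\bf{#1}}}
\newcommand\KK{{\mathcal K}}
\newcommand\FF{{\mathbb{F}}}
\newcommand\QQ{{\mathbb{Q}}}
\newcommand\ZZ{{\mathbb{Z}}}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Character values bound cyclic composition factors}
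\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group with a composition factor of prime order $p$.
For all but finitely many $p$, we show that the character values of $G$
generate a field of degree at least $\varphi(p-1)$, and we determine how
large a field some single irreducible character must generate. Both
bounds are attained for every $p$. For $p$-solvable groups they hold
whenever $p\ge17$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{intro}

Our aim is to extend to arbitrary finite groups, with sharp bounds,
Thompson's theorem that only finitely many primes occur as orders of
composition factors of groups with a rational character table.
Gow~\cite{gow} showed that in the solvable case these primes are $2$, $3$
and $5$. Thompson~\cite{thompson} proved that in general they are at most
$11$, and Guo, Liu and Xiong~\cite{glx} have recently excluded $7$ and $11$.

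The following notation is fixed for the whole paper. $G$ is a finite
group, $p$ is a prime, and $\varphi$ is Euler's function. The values of a
character $\chi$ generate the field $\QQ(\chi)$, and the values of all
characters of $G$ generate the field $\QQ(G)$. Put
$$
f(G)=\max_{\chi\in\Irr(G)}|\QQ(\chi):\QQ|,
\qquad
\kappa(p)=\min_{m\mid p-1}\ \max\Bigl\{\varphi(m),\frac{p-1}{m}\Bigr\}.
$$

\begin{theorem} \label{main}
There is an absolute constant $p_0$ with the following property. If $G$
has a composition factor of prime order $p\ge p_0$, then
\begin{enumerate}
\item $f(G)\ge\kappa(p)$, and
\item $|\QQ(G):\QQ|\ge\varphi(p-1)$.
\end{enumerate}
\end{theorem}

Neither bound can be improved for any $p$. Indeed, let $m$ divide $p-1$,
and let $G$ be the subgroup of order $pm$ in the affine group of the line
over $\FF_p$. Then $f(G)=\max\{\varphi(m),(p-1)/m\}$, and for $m=p-1$ the
field $\QQ(G)$ has degree $\varphi(p-1)$.

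Some primes must be omitted. The Frobenius groups $\FF_5^2\rtimes Q_8$ and
$\FF_{11}^2\rtimes\SL_2(5)$ have $\QQ(G)=\QQ$ and $\QQ(\sqrt5)$, so both
bounds fail for $p=5$ and $p=11$. We expect that there are no other
exceptions. However, we do not compute $p_0$, and so we do not recover the
numerical bounds of \cite{thompson} and~\cite{glx}. For $p$-solvable groups
we can be explicit.

\begin{theorem} \label{psolvable}
Both bounds of Theorem~\ref{main} hold if $G$ is $p$-solvable, $p$ divides
$|G|$, and $p\ge17$.
\end{theorem}

For solvable $G$, the prime divisors of $|G|$ were bounded in terms of
$|\QQ(G):\QQ|$ by Farias e Soares~\cite{fs}, and in terms of $f(G)$ by
Tent~\cite{tent}. The nonabelian composition factors of rational groups
were found by Feit and Seitz~\cite{feitseitz}. Trefethen~\cite{tref}
showed that a bound on $f(G)$ leaves only finitely many possible
composition factors of Lie type (see also~\cite{moreto}). For the cyclic
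composition factors of a general group, we know of no earlier bound even
when $f(G)=2$. The next result supplies this missing part.

\begin{corollary} \label{degreek}
For each $k$, only finitely many simple groups other than alternating
groups are composition factors of groups $G$ with $f(G)\le k$. For large
$k$, the cyclic ones are exactly those of prime order $p=am+1$ with
$a\le k$ and $\varphi(m)\le k$. In particular, $p=O(k^2\log\log k)$.
\end{corollary}

The proof also applies to conjugacy classes. Here the solvable case with
$k=2$ is due to Chillag and Dolfi~\cite{cd}. The abelian composition
factors of groups with few irrational classes were asked about
in~\cite{souza}.

\begin{corollary} \label{classes}
The orders of the cyclic composition factors of $G$ are bounded in terms
of the exponent of $\Gal(\QQ(G)/\QQ)$. In particular, they are bounded in
terms of $k$ if the generators of each cyclic subgroup of $G$ lie in at
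most $k$ conjugacy classes.
\end{corollary}

Our starting point was the paper of Goldstein and Guralnick~\cite{gg} on
groups all of whose complex representations can be realized over $\QQ$.
By \cite[Corollary 9.1]{gg}, a chief factor of such a group of odd order
$p^n$ carries a nonzero invariant quadratic form. A vector $v$ at which the
form is nonzero is conjugate to $2v$, and so $p=3$. This argument goes
back to Gow. Theorem~\ref{main} says what survives when there is no
hypothesis on the character values or the Schur indices.

We outline the proof. As in \cite{gow} and~\cite{fs}, we consider the
number $m(v)$ of scalar multiples of a vector $v$ that are conjugate to
$v$. Each nonzero $v$ in the dual of a chief factor gives a character whose
field has degree at least $(p-1)/m(v)$ (Section~\ref{chief}). We look for a
$v$ such that a second character has a field of degree at least
$\varphi(m(v))$.

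For a coprime action, the search reduces to Frobenius complements
(Section~\ref{coprime}). This proves Theorem~\ref{psolvable} without the
classification of finite simple groups.

In general we use the classification, together with a form of Clifford
reduction that keeps control of the fields of ordinary characters
(Section~\ref{clifford}). In the reduced group, most components of Lie type
in characteristic $p$ already have large fields of values
(Section~\ref{lie}). Large alternating components are handled by writing
down a vector (Section~\ref{alternating}). In the remaining cases of large
dimension we count eigenvectors (Section~\ref{large}). The hardest case of
small dimension is the natural module for $\SL_2(p)$, where we have to
return to $G$ itself (Section~\ref{small}).

\section{Fields of values} \label{fields}

All constants, including those implied by $O(\cdot)$ and by the word
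``large'', are absolute. Logarithms have base $2$, and $\omega(a)$ is the
number of prime divisors of $a$. We use the standard estimates
$$
\varphi(a)\varphi(b)\le\varphi(ab)\le b\,\varphi(a),\qquad
\varphi(a)=a^{1-o(1)},\qquad \omega(a)=o(\log a),
$$
and $\varphi(a)\ge\sqrt a$ for $a\ne2,6$. Our reference for Clifford theory
is \cite[Chapter 6]{isaacs}.

Write $\QQ_a$ for the field of $a$-th roots of unity. For $m$ dividing
$p-1$, let $K_m$ be the subfield of $\QQ_p$ of degree $(p-1)/m$ over $\QQ$.
Let $\KK$ be the set of all subfields of the fields $\QQ(\chi)$ with
$\chi\in\Irr(G)$.

Call a field $E$ \mathdef{dense} if $E\subseteq\QQ_a$ for some
$a\le|E:\QQ|^3$. Every cyclotomic field is dense. Call $G$ \mathdef{good}
if it satisfies (1) and (2) of Theorem~\ref{main}, and also
\begin{enumerate}
\item[(3)] $\KK$ contains a dense field of degree at least $p^{1/3}$.
\end{enumerate}
A group with a good quotient is good. We shall prove the following
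stronger form of Theorem~\ref{main}.

\begin{theorem} \label{good}
If $p$ is large, then every finite group with a composition factor of
order $p$ is good.
\end{theorem}

\begin{proof}[Proof of Corollaries \ref{degreek} and~\ref{classes}]
Corollary~\ref{degreek} follows from Theorem~\ref{main}(1), the affine
examples, and Trefethen's theorem. Note that for $k\ge p_0$, all primes
$p<p_0$ satisfy $\kappa(p)\le k$. Note also that $\varphi(m)\le k$ implies
$m=O(k\log\log k)$.

Let $e$ be the exponent of $\Gal(\QQ(G)/\QQ)$, and let $p$ be large. By (3),
$\QQ(G)$ has a subfield $E\subseteq\QQ_a$ of degree $d\ge p^{1/3}$, with
$a\le d^3$. The abelian group $\Gal(E/\QQ)$ is generated by $\omega(a)+1$
elements. Hence $\log d\le(\omega(a)+1)\log e$, and this bounds $d$ in
terms of $e$. Under the last hypothesis of Corollary~\ref{classes}, the
Galois orbits on conjugacy classes have length at most $k$, so $e$ divides
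$k!$.
\end{proof}

We have two ways of recognizing good groups.

\begin{lemma} \label{criterion}
Let $p$ be large. Then $G$ is good in each of these cases.
\begin{enumerate}
\item[(a)] $\KK$ contains a dense field of degree at least $p$.
\item[(b)] For some $m$ dividing $p-1$, the set $\KK$ contains $K_m$ and a
dense field $E$, unramified at $p$, of degree at least $\varphi(m)$.
\end{enumerate}
In case (b), the bounds (1) and (2) hold for any $p$, whether or not $E$ is
dense.
\end{lemma}

\begin{proof}
Case (a) is clear, as is (1) in case (b). Since $E\cap K_m=\QQ$, we have
$$
|\QQ(G):\QQ|\ge|E:\QQ|\,|K_m:\QQ|\ge\varphi(m)\frac{p-1}{m}\ge\varphi(p-1).
$$
If $|K_m:\QQ|\ge p^{1/3}$, then $K_m$ is dense. Otherwise the displayed
inequality gives $|E:\QQ|\ge p^{1/3}$ for large $p$.
\end{proof}

\section{Chief factors} \label{chief}

In proving Theorems \ref{psolvable} and~\ref{good}, we may assume that $G$
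has a composition factor of order $p$ and that no proper quotient of $G$
has one. We do so from now on. Then $G$ has a unique minimal normal
subgroup $M$, and $M$ is an elementary abelian $p$-group. Let $V_0=\Irr(M)$,
written additively. This is an irreducible $\FF_pG$-module.

Whenever a group acts linearly on an $\FF_p$-space and $v$ is a nonzero
vector, we let $m(v)$ be the number of $\lambda\in\FF_p^\times$ such that
$\lambda v$ is in the orbit of $v$. These $\lambda$ form a subgroup, so
$m(v)$ divides $p-1$.

\begin{lemma} \label{multiplier}
If $0\ne v\in V_0$, then $K_{m(v)}\in\KK$.
\end{lemma}

\begin{proof}
Let $\chi\in\Irr(G)$ lie over $v$. Then $\chi_M$ is a multiple of the sum
of the characters in the orbit of $v$. The automorphism
$\zeta\mapsto\zeta^\lambda$ of $\QQ_p$ carries this orbit to the orbit of
$\lambda v$. Thus $\QQ(\chi_M)=K_{m(v)}$.
\end{proof}

\section{Coprime actions} \label{coprime}

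A linear group is \mathdef{fixed-point-free} if no nonidentity element
fixes a nonzero vector. In a finite group of this kind, abelian subgroups
are cyclic and Sylow subgroups are cyclic or generalized quaternion. By a
theorem of Zassenhaus, a nontrivial perfect subgroup is isomorphic to
$\SL_2(5)$. See \cite[\S18]{passman}.

\begin{theorem} \label{coprimethm}
Let $p\ge17$, let $H$ be a $p'$-group, and let $V\ne0$ be an
$\FF_pH$-module with Brauer character $\psi$. Then
$\varphi(m(v))\le|\QQ(\psi):\QQ|$ for some nonzero $v\in V$.
\end{theorem}

\begin{proof}
Choose $S\le H$ maximal subject to $C_V(S)\ne0$. Each nonzero
$v\in C_V(S)$ has stabilizer $S$, so the stabilizer of the line through $v$
normalizes $S$. Thus $m(v)$ is the same for $N_H(S)/S$ as for $H$. The
Brauer character of $C_V(S)$ at $g\in N_H(S)$ is the average of $\psi$ over
$gS$, and so lies in $\QQ(\psi)$. Replacing $H$ and $V$ by $N_H(S)/S$ and
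$C_V(S)$, we may assume that $H$ is fixed-point-free.

Let $n=\dim V$, let $Z$ be the group of scalars in $H$, and put $z=|Z|$.
Then $\QQ_z\subseteq\QQ(\psi)$. The stabilizer of the line through $v$ is
cyclic of order $m(v)$; write $m(v)=z\,c(v)$. We are done if $c(v)=1$ for
some $v$. In particular, we may assume $n\ge2$.

Let $A$ be a maximal abelian normal subgroup of $H$, and put $C=C_H(A)$ and
$b=|A:Z|$. Let $u$ be the number of distinct linear constituents of
$\psi_A$. They are all faithful. Hence they are permuted freely by the
abelian group $H/C$, and $|H:C|$ divides both $u$ and $n$. They are also
permuted freely by the stabilizer of $\psi_A$ in $\Gal(\QQ_{|A|}/\QQ)$, so
\begin{equation} \label{lower}
|\QQ(\psi):\QQ|\ge\varphi(z)\varphi(b)/u.
\end{equation}

Every abelian characteristic subgroup of $C$ lies in $A=Z(C)$. By the facts
recalled above, either $C=A$, or the generalized Fitting subgroup of $C$ is
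$AQ$ with $Q\cong Q_8$ or $\SL_2(5)$. Suppose the latter. Then $C/A$ embeds
in $\Aut(Q)$, which is $\Sym_4$ or $\Sym_5$. Since abelian subgroups are
cyclic, $|A|$ is twice an odd number, and it is prime to $15$ if
$Q\cong\SL_2(5)$. Since $-1\in Z$, the number $b$ is odd. The faithful
irreducible characters of $Q$ have even degree, so $n$ is even and
$u\le n/2$.

We now count lines. Call a subgroup of prime order of $H/Z$
\mathdef{inner} if it lies in $A/Z$, and \mathdef{outer} otherwise. A
nonscalar element fixes a proportion at most $2/(p+1)$ of the lines. An
inner subgroup that fixes a line has order dividing $p-1$. So the
proportion of lines fixed by some inner subgroup is at most
$2\omega(p-1)/(p+1)\le1/5$.

An element $g\notin A$ has a conjugate $g'\ne g$, and the
$\lambda$-eigenspaces of $g$ and $g'$ meet in $0$. Thus each eigenspace of
$g$ has dimension at most $n/2$. The proportion of lines fixed by $g$ is
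therefore at most
$$
\epsilon_n=\frac{2}{17^{n/2}+1}\quad(n\text{ even}),\qquad
\epsilon_n=\frac{3}{17^{(n+1)/2}}\quad(n\text{ odd}).
$$
Let $w_n$ be the largest integer with $w_n\epsilon_n<4/5$. Given at most
$w_n$ outer subgroups, some line is fixed by none of them and by no inner
subgroup. We have
$$
\begin{array}{c|ccccccc}
n&2&3&4&5&6&7&8\\ \hline
w_n&7&77&115&1310&1965&22272&33408
\end{array}
$$
Moreover $w_n>n^5$ for $n\ge7$, and $w_n>120(n/2)^5$ for even $n\ge10$.
Let $w$ be the total number of outer subgroups. We are done if $w\le w_n$.

Suppose first that $C\ne A$ and $n=2$. Then $A=Z$ and $H=C$. An outer
automorphism of $\SL_2(5)$ interchanges its two characters of degree $2$, so
$H/Z$ is not $\Sym_5$. If $H/Z$ is a proper subgroup of $\Sym_4$, then
$w\le7$. If $H/Z\cong\Sym_4$, then $H$ contains a quaternion group of order
$16$, and $\sqrt2\in\QQ(\psi)\setminus\QQ_z$. The seven cyclic subgroups of
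$H/Z$ of order $3$ or $4$ fix at most $14$ of the $p+1$ lines, so
$c(v)\le2$ for some $v$. If $H/Z\cong\Alt_5$, then
$\sqrt5\in\QQ(\psi)\setminus\QQ_z$ and $3\nmid z$. The six subgroups of
order $5$ fix at most $12$ lines, so $c(v)\le3$ for some $v$. In both cases
$\varphi(m(v))\le2\varphi(z)\le|\QQ(\psi):\QQ|$.

We may now assume that $C=A$ or $n\ge4$. If $C=A$, then $C/Z$ contains no
outer subgroup. If $C\ne A$, it contains at most $41$. Indeed, such a
subgroup has order prime to $b$, because Sylow subgroups of odd order are
cyclic. It is therefore determined by its image in $C/A$, and $\Sym_5$ has
$41$ subgroups of prime order.

It follows that the stabilizer of some line meets $C$ in $Z$. For this
line, $c(v)$ divides the exponent $e$ of $H/C$. By \eqref{lower}, we are
done unless
$$
H\ne C\quad\text{and}\quad\varphi(b)<eu.
$$
Assume this, and let $j$ be the number of subgroups of prime order of
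$H/C$. At most $j|C:Z|$ outer subgroups lie outside $C/Z$.

Let $C=A$, so that $w\le jb$. For $n=2,3,5$ we have $j=1$ and
$b\le6,30,90$ respectively. For $n=4$, either $j=1$ and $b\le42$, or $j=3$,
$e=2$ and $b\le18$. For $n=6$ we have $j\le2$ and $b\le120$. For $n\ge7$ we
have $j<n$ and $b<n^4$. In each case $w\le w_n$.

Let $C\ne A$, so that $w\le41+jb|C:A|$ with $b>1$ odd and
$\varphi(b)<(n/2)^2$. For $n=4$ we have $j=1$ and $b=3$. Then $Q\cong Q_8$
and $w\le41+72$. For $n=6$ we have $j=1$ and $b\le15$, so $w\le1841$. For
$n=8$ we have $j\le3$ and $b\le21$, so $w\le7601$. For $n\ge10$ we have
$j<n/2$ and $b<(n/2)^4$, so $w\le120(n/2)^5$. Again $w\le w_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{psolvable}]
By the reduction in Section~\ref{chief}, $G/M$ is a $p'$-group. The Brauer
character $\psi$ of $V_0$ is a sum of Galois conjugates of one irreducible
character of $G/M$. So $\QQ(\psi)$ lies in $\KK$ and is unramified at $p$.
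Now apply Theorem~\ref{coprimethm} and Lemmas \ref{multiplier}
and~\ref{criterion}.
\end{proof}

\section{Clifford theory} \label{clifford}

When $p$ divides $|G:M|$, the Brauer character of $V_0$ need not come from
a single Galois orbit of ordinary characters. We keep track of a family of
ordinary characters instead.

Let $V$ be a subspace of $V_0$ such that $V_0$ is the direct sum of the
distinct $G$-translates of $V$. Let $J$ be the stabilizer of $V$ in $G$, and
let $H$ be the image of $J$ in $\GL(V)$. Then $H$ is irreducible. The
stabilizer in $G$ of a line of $V$ lies in $J$, so for $v\in V$ the number
$m(v)$ is the same for $H$ as for $G$. Given a normal subgroup $N$ of $H$, we
call $(V,N)$ a \mathdef{reduction} if the following hold.
\begin{enumerate}
\item[(R1)] $N/Z(N)$ is a direct product of simple groups, some of which
may have prime order.
\item[(R2)] Every irreducible $\FF_pN$-submodule of $V$ is faithful.
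\item[(R3)] If $\chi\in\Irr(H)$ lies over a faithful irreducible character
of $N$, then $\QQ(\chi)\in\KK$.
\end{enumerate}

\begin{lemma} \label{reduction}
There is a reduction with $C_H(N)=Z(N)$. If $G/C_G(M)$ is nontrivial and
has trivial Fitting subgroup, it can be chosen so that $N$ contains a
nonabelian simple group.
\end{lemma}

\begin{proof}
The pair $(V_0,1)$ is a reduction. Let $(V,N)$ be any reduction with
$C_H(N)\ne Z(N)$. Choose a minimal normal subgroup $R/Z(N)$ of $H/Z(N)$
with $R\le C_H(N)$, and put $N_1=NR$. Then $Z(N)$ is central in $N_1$, and
$N_1/Z(N)=N/Z(N)\times R/Z(N)$. So every quotient of $N_1$ satisfies (R1).

Let $Y$ be the kernel of $N_1$ on some irreducible $N_1$-submodule of $V$.
By (R2), $Y\cap N=1$. Let $V_1$ be the sum of the irreducible
$N_1$-submodules with kernel $Y$. By Clifford's theorem, $V$ is the direct
sum of the $H$-translates of $V_1$, and the stabilizer of $V_1$ in $H$ is
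$H_1=N_H(Y)$. We claim that $(V_1,N_1/Y)$ is a reduction. Only (R3) needs
proof.

Let $\psi\in\Irr(H_1)$ lie over a character $\eta\in\Irr(N_1)$ with kernel
$Y$. The inertia group of $\eta$ in $H$ is contained in $H_1$, so
$\chi=\psi^H$ is irreducible. Moreover, $\psi$ is the only constituent of
$\chi_{H_1}$ lying over an irreducible character of $N_1$ with kernel $Y$.
Galois automorphisms preserve kernels, and so
$\QQ(\psi)\subseteq\QQ(\chi)$. As $R$ centralizes $N$, the restriction
$\eta_N$ is a multiple of one irreducible character. This character is
faithful because $Y\cap N=1$. Hence $\QQ(\chi)\in\KK$, proving the claim.

Either $V_1$ is smaller than $V$, or $V_1=V$, $Y=1$ and $N_1>N$. So
repeating this step, starting from $(V_0,1)$, leads to a reduction with
$C_H(N)=Z(N)$. Under the additional hypothesis, the first step produces a
nontrivial product of nonabelian simple groups. At every later step, $N$
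embeds in $N_1/Y$.
\end{proof}

Let $N$ be any finite group that satisfies (R1) and has cyclic center $A$.
Then $N$ is the central product of its Fitting subgroup $F$ and its
components $L_1,\dots,L_s$. Here $F/A$ is abelian, $Z(F)=A$, and
$Z(L_i)\le A$. Put $S_i=L_i/Z(L_i)$.

\begin{lemma} \label{faithful}
Let $\theta$ be a faithful linear character of $A$. For each $i$, let
$\eta_i$ be a nonprincipal irreducible character of $L_i$ lying over
$\theta_{Z(L_i)}$. Then some faithful irreducible character of $N$
restricts to a multiple of $\theta$ on $A$ and to a multiple of $\eta_i$ on
each $L_i$.
\end{lemma}

\begin{proof}
Take the central product of the $\eta_i$ with an irreducible character of
$F$ lying over $\theta$. A minimal normal subgroup of $N$ either lies in
$A$ or is one of the $L_i$, so it is not in the kernel.
\end{proof}

For the rest of the paper $p$ is large, and $(V,N)$ is a reduction as in
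Lemma~\ref{reduction}. By (R2), $A=Z(N)$ is cyclic, and no nontrivial normal
subgroup of $N$ fixes a nonzero vector. Since $H$ is irreducible, $F$ is a
$p'$-group. Let $Z\le A$ be the group of scalars in $H$, and put
$$
n=\dim V,\qquad z=|Z|,\qquad t=|H:C_H(A)|.
$$

An irreducible $N$-submodule of $V\otimes\overline{\FF}_p$ is faithful. It
is the tensor product of an $F$-module of dimension $|F:A|^{1/2}$ and
faithful irreducible $L_i$-modules, say of dimension $d_i\ge2$. Its
$H$-conjugates afford $t$ distinct characters of $A$. Hence
\begin{equation} \label{dimension}
n\ge t\,|F:A|^{1/2}d_1\cdots d_s.
\end{equation}

Let $E_A$ be the subfield of $\QQ_{|A|}$ fixed by the image of $H$ in
$\Aut(A)=(\ZZ/|A|\ZZ)^\times$. It is unramified at $p$. If $\chi\in\Irr(H)$
lies over a faithful irreducible character of $N$, then $\QQ(\chi_A)=E_A$.
Such a $\chi$ exists by Lemma~\ref{faithful}. Thus
\begin{equation} \label{EA}
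\QQ_z\subseteq E_A\in\KK,\qquad |E_A:\QQ|=\varphi(|A|)/t.
\end{equation}
In particular, by Lemmas \ref{multiplier} and~\ref{criterion}, $G$ is good
if some line of $V$ has stabilizer $Z$ in $H$.

\section{Groups of Lie type} \label{lie}

We need some results of Deligne and Lusztig \cite[4.2, 5.7, 6.3]{dl}. Let
$\widehat L$ be the group of $\FF_\ell$-points of a simply connected simple
algebraic group of rank $\rho$, with Weyl group $W$ and weight lattice
$\Lambda$. The set $\Irr(\widehat L)$ is partitioned into series, labelled
by certain $W$-orbits on $\Lambda\otimes\QQ/\ZZ$. A maximal torus $T$ of
$\widehat L$ and a linear character $\vartheta$ of $T$ determine an orbit
$Wx$, where $x$ has the same order as $\vartheta$. The pair
$(T,\vartheta^j)$ determines the orbit of $jx$. They also determine a
nonzero virtual character $R_T(\vartheta)$. Its constituents lie in the
series of $Wx$, lie over the restriction of $\vartheta$ to
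$Z(\widehat L)$, and are nonprincipal if $\vartheta\ne1$. Finally,
$R_T(\vartheta)^\sigma=R_T(\vartheta^\sigma)$ for every Galois automorphism
$\sigma$.

Schur multipliers and automorphisms of simple groups can be found in
\cite[\S\S2.5, 6.1]{gls}.

\begin{lemma} \label{bigfield}
Let $N'$ be a normal subgroup of a finite group $H'$. Assume that $N'$
satisfies (R1) and has cyclic center. Let $L$ be a component of $N'$ that is
a central quotient of a group $\widehat L$ as above. Suppose that
$\ell\ge p-1$, and that $\rho\ge2$ or $\ell\ge p^2$. Then there is
$\chi\in\Irr(H')$, lying over a faithful irreducible character of $N'$, such
that $\QQ(\chi)$ contains a dense field of degree at least $p$.
\end{lemma}

\begin{proof}
Put $d=1$ in type $A_1$, $d=2$ in the exceptional types (including
${}^3D_4$), and $d=\max\{2,\rho-1\}$ otherwise. Thus $\rho\le4d$.

The group $\widehat L$ has a semisimple element of order at least
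$\ell^d/4$. Indeed, the linear and unitary groups have cyclic tori of order
$(\ell^{\rho+1}-\epsilon^{\rho+1})/(\ell-\epsilon)$, with $\epsilon=1$ and
$-1$ respectively. Groups of type $B_\rho$ and $C_\rho$ have semisimple
elements of order at least $(\ell^\rho+1)/2$. Groups of type $D_\rho$ and
${}^2D_\rho$ contain one of type $B_{\rho-1}$. The exceptional groups
contain $\SL_3(\ell)$. Let $T$ be a maximal torus containing such an element.

Fix a faithful linear character $\theta$ of $Z(N')$, and lift
$\theta_{Z(L)}$ to $Z(\widehat L)$. Its extensions to $T$ form a coset of
the character group of $T/Z(\widehat L)$. Considering one prime at a time,
we find an extension $\vartheta$ whose order $a$ is at least the exponent
of $T/Z(\widehat L)$. Since $|Z(\widehat L)|\le\rho+1$ and $\ell$ is large,
$$
a\ge\frac{\ell^d}{4(\rho+1)}\ge\ell^{9d/10}.
$$
Let $Wx$ be the orbit determined by $(T,\vartheta)$, and let $\eta$ be a
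constituent of $R_T(\vartheta)$. Then $\eta$ is a nonprincipal character of
$L$ lying over $\theta_{Z(L)}$.

For each faithful linear character $\mu$ of $Z(L)$, choose a Galois
conjugate $\eta_\mu$ of $\eta$ lying over $\mu$, taking $\eta$ itself when
$\mu=\theta_{Z(L)}$. Identify each $H'$-conjugate of $L$ with $L$ by some
conjugation, and assign to it the $\eta_\mu$ that is compatible with
$\theta$. By Lemma~\ref{faithful}, some faithful irreducible character of
$N'$ lies over all of these. Let $\chi\in\Irr(H')$ lie over it. Every
constituent of $\chi_L$ is conjugate under $\Aut(L)$ to some $\eta_\mu$.
So $\chi_L$ has at most $|Z(L)|\,|\Out(L)|=O(\rho^2\log\ell)$ distinct
constituents, and $\eta$ is one of them.

Let $\sigma$ be a Galois automorphism fixing $\chi$, and suppose it raises
$a$-th roots of unity to the power $j$. Then $\eta^\sigma$ is a constituent
of $\chi_L$ in the series of $jx$. The $j\in(\ZZ/a\ZZ)^\times$ for which
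$jx$ lies in a given $W$-orbit, if there are any, form a coset of the group
$B=\{j:jx\in Wx\}$. Now $B$ is an abelian quotient of a subgroup of $W$, and
$W$ acts faithfully on at most $30\rho$ points. An abelian quotient of a
permutation group of degree $y$ has order at most $3^{y/3}$
(see~\cite{kp}). Thus $|B|\le3^{10\rho}$.

The number of $j$ that arise is therefore
$O(3^{10\rho}\rho^2\log\ell)$, which is at most $\ell^{d/20}$. Hence
$\QQ(\chi)\cap\QQ_a$ has degree at least
$$
\varphi(a)\ell^{-d/20}\ge a^{3/4}\ge\ell^{2d/3}\ge p.
$$
The first inequality shows that this field is dense.
\end{proof}

\begin{corollary} \label{notgood}
Suppose that $G$ is not good.
\begin{enumerate}
\item If $S_i$ is of Lie type in characteristic $p$, then
$S_i\cong\PSL_2(p)$.
\item $C_G(M)=M$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $p$ is large, there are no Suzuki groups, Ree groups or exceptional
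Schur multipliers in characteristic $p$. So (1) follows from (R3) and
Lemmas \ref{bigfield} and~\ref{criterion}(a).

Suppose that (2) fails. Let $M_1/M$ be a minimal normal subgroup of $G/M$
with $M_1\le C_G(M)$. If $M_1/M$ is abelian, it is a $p'$-group. Then
$M_1=M\times O_{p'}(M_1)$, contrary to the uniqueness of $M$. So $M_1/M$ is
a power of a nonabelian simple group $S$. Uniqueness gives $M\le[M_1,M_1]$,
whence $p$ divides the order of the Schur multiplier of $S$. This forces
$S\cong\PSL_j(\ell)$ with $p\mid(j,\ell-1)$, or $S\cong\PSU_j(\ell)$ with
$p\mid(j,\ell+1)$. Lemma~\ref{bigfield}, applied to $M_1/M$ in $G/M$, now
shows that $G$ is good.
\end{proof}

For $\epsilon=\pm1$, let $E_\epsilon$ be the maximal real subfield of
$\QQ_{(p+\epsilon)/2}$.

\begin{lemma} \label{psl2}
If some $S_i$ is isomorphic to $\PSL_2(p)$, then the compositum
$E_AE_\epsilon$ lies in $\KK$ for each $\epsilon$.
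\end{lemma}

\begin{proof}
The group $L=L_i$ is $\SL_2(p)$ or $\PSL_2(p)$. It has a cyclic torus $T$ of
order $p+\epsilon$ or $(p+\epsilon)/2$ respectively. Let $\vartheta$ be a
faithful linear character of $T$. From the character table, $L$ has a
faithful irreducible character $\eta$ of degree $p-\epsilon$, invariant
under $\Aut(L)$, whose value at a generator $x$ of $T$ is
$-\epsilon(\vartheta(x)+\vartheta(x)^{-1})$. Since $|Z(L)|\le2$, we may use
this character on every $H$-conjugate of $L$ in Lemma~\ref{faithful}. If
$\chi\in\Irr(H)$ lies over the resulting character of $N$, then $\chi_L$ is
a multiple of $\eta$. So $\QQ(\chi)$ contains both $E_\epsilon$ and $E_A$.
\end{proof}

\section{Alternating groups} \label{alternating}

Let $D$ be the fully deleted permutation module for $\Sym_r$ over $\FF_p$.
It is the space of $r$-tuples with sum $0$, taken modulo the constant
tuples if $p$ divides $r$. By results of James~\cite{james} and
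Wagner~\cite{wagner}, the following holds for large $r$ and every odd $p$.
A nontrivial irreducible $\overline{\FF}_p$-module of dimension at most
$r^{5/4}$ for the double cover of $\Alt_r$ is isomorphic to
$D\otimes\overline{\FF}_p$.

\begin{lemma} \label{alt}
There is a constant $r_0\ge7$ such that $G$ is good whenever some $S_i$ is
isomorphic to $\Alt_r$ with $r\ge r_0$ and $n\le r^{5/4}$.
\end{lemma}

\begin{proof}
Put $L=L_i$. By the result just quoted, $L\cong\Alt_r$, and $V$ is a direct
sum of copies of $D$ as an $L$-module. Since $n<(r-2)^2$, it follows from
\eqref{dimension} that $L$ is normal in $H$. Let $H$ act on $D$ through the
conjugation map $\pi:H\to\Aut(L)=\Sym_r$. Then $V\cong D\otimes U$ as an
$H$-module, where $U=\Hom_L(D,V)$. The group $L$ acts trivially on $U$, and
$e=\dim U\le2r^{1/4}$. Let $\overline H$ be the image of $H$ in $\GL(U)$,
and let $Z'$ be the group of scalars in $\overline H$.

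We first find $v$ such that $m(v)$ divides $|Z'|$. Vectors of $V$ are
represented by $r$-tuples of elements of $U$ with sum $0$. Choose a basis
$u_1,\dots,u_e$ of $U$. Form a tuple with $2j$ entries $u_j$ for each $j$,
one further entry $-\sum_j 2ju_j$, and all other entries $0$. Let $v$ be the
vector it represents. In this tuple $u_j$ occurs $2j$ or $2j+1$ times, $0$
occurs more than $2e+1$ times, and any other vector occurs at most once.

Suppose that $gv=\lambda v$ with $g\in H$. Then for some $c\in U$, the affine
map $x\mapsto\lambda^{-1}gx+c$ of $U$ preserves these multiplicities. It
therefore fixes $0$ and every $u_j$. So $g$ acts on $U$ as the scalar
$\lambda$, and $m(v)$ divides $|Z'|$.

By Lemmas \ref{multiplier} and~\ref{criterion}(b), it remains to show that
$\QQ_{|Z'|}\in\KK$. Write $N=L\times N_0$. Then $N_0$ satisfies (R1) and has
center $A$. It acts trivially on $D$, so we may identify it with its image
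in $\overline H$. A common eigenvector of $AZ'$ in
$U\otimes\overline{\FF}_p$ gives a linear character $\theta$ of $AZ'$ that
is faithful on $A$ and on $Z'$. By Lemma~\ref{faithful}, there is a faithful
$\eta\in\Irr(N_0)$ lying over $\theta_A$. Since $N_0\cap Z'\le A$, it
extends to a character of the central product $N_0Z'$ lying over $\theta$.
Let $\beta\in\Irr(\overline H)$ lie over this extension. As $Z'$ is central
in $\overline H$, we have $\QQ_{|Z'|}\subseteq\QQ(\beta)$.

Regard $\beta$ as a character of $H/L$. Let $\tau$ be the composite of $\pi$
with the standard character of $\Sym_r$ of degree $r-1$. It is
rational-valued, and irreducible on $L$. By Gallagher's theorem,
multiplication by $\tau$ is an injection from $\Irr(H/L)$ to $\Irr(H)$.
Hence $\QQ(\beta)=\QQ(\beta\tau)$. Finally, $\beta\tau$ lies over the
faithful character $\tau_L\times\eta$ of $N$, so $\QQ(\beta)\in\KK$ by (R3).
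\end{proof}

\section{Large dimensions} \label{large}

In this section and the next we assume that $G$ is not good, and we work
toward a contradiction. We have the following information.
\begin{enumerate}
\item[(i)] If $S_i$ is of Lie type in characteristic $p$, then
$S_i\cong\PSL_2(p)$.
\item[(ii)] If $S_i\cong\Alt_r$ with $r\ge r_0$, then $r<n^{4/5}$.
\item[(iii)] For every other $S_i$, we have $\log|\Aut(S_i)|=O(\log^2n)$.
\item[(iv)] $|A|\le(pn)^3$.
\end{enumerate}
Statements (i) and (ii) come from Corollary~\ref{notgood} and
Lemma~\ref{alt}. The bounds of Landazuri and Seitz~\cite{lanseitz} show that
a simple group $S$ of Lie type with a nontrivial projective representation
of degree $d$ in cross characteristic has $\log|\Aut(S)|=O(\log^2d)$.
Together with the classification, this gives (iii). If (iv) failed, then by
\eqref{EA} the field $E_A$ would have degree at least
$|A|^{2/3}/n\ge|A|^{1/3}>p$. It would be dense, contrary to
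Lemma~\ref{criterion}(a).

Let $H_0$ be the subgroup of $H$ that centralizes $F$ and normalizes every
$L_i$. Since $C_H(N)=A$, the group $H_0/A$ embeds in $\prod_i\Aut(S_i)$. At
most $|\Aut(F/A)|\,|\Hom(F/A,A)|$ automorphisms of $F$ are trivial on $A$. By
\eqref{dimension}, we have $t\le n$, $|F:A|\le n^2$ and $s\le\log n$.
Consequently
\begin{equation} \label{order}
\log|H:H_0|=O(\log^2n).
\end{equation}

We bound eigenspaces by generating a component with conjugates of an
element, in the manner of Hall, Liebeck and Seitz~\cite{hls}. Two facts
about a nonabelian finite simple group $S$ are needed. First, $S$ is
generated by two elements~\cite{ag}, and so the same is true of its perfect
central extensions. Second, by a theorem of Liebeck and Shalev
\cite[Theorem 1.1]{liesha}, there is a constant $c_0$ such that $B^j=S$
whenever $B$ is a normal subset of $S$ with $|B|>1$ and
$j\ge c_0\log|S|/\log|B|$.

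For $g\in H$, put $\delta(g)=\min_{\lambda\in\FF_p^\times}\rank(g-\lambda)$.
For $g\in H_0$, put $c_i(g)=|S_i:C_{S_i}(g)|$.

\begin{lemma} \label{support}
Let $g\in H$ be nonscalar.
\begin{enumerate}
\item If $g\in A$ or $g\notin H_0$, then $\delta(g)\ge n/8$.
\item If $g\in H_0$, then $\delta(g)\ge\alpha n\log c_i(g)/\log|S_i|$ for
every $i$, where $\alpha>0$ is a constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu(x)=\rank(x-1)$. This is a class function with
$\nu(xy)\le\nu(x)+\nu(y)$ and $\nu([x,y])\le2\delta(x)\le2\nu(x)$. If
$x_1,\dots,x_j$ generate a group containing a nontrivial normal subgroup of
$N$, they have no common nonzero fixed vector, and so
$\nu(x_1)+\dots+\nu(x_j)\ge n$.

If $g\in A$, then $\langle g\rangle$ is normal in $H$, and $H$ permutes the
eigenspaces of $g$. By irreducibility, $\delta(g)\ge n/2$.

If $g$ does not centralize $F$, choose $x\in F$ with $y=[g,x]\ne1$. Either
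$y$ or some commutator $[y,x']$ with $x'\in F$ is a nonidentity element of
$A$. Hence $n\le2\nu(y)\le4\delta(g)$.

Suppose that $g$ does not normalize $L=L_i$. Let $x_1,x_2$ generate $L$, and
put $y_j=[g,x_j]$. Distinct components commute, so $y_j$ acts on $L$ as
$x_j$ does. Choose $x\in L$ with $[x_1,x]\notin Z(L)$. The group
$\langle y_1,y_2,y_1^x,y_2^x\rangle$ meets $L$ in a normal subgroup of $L$
containing $[y_1,x]=[x_1,x]$. So it contains $L$, and $n\le8\delta(g)$. This
proves (1).

For (2), we may assume $c_i(g)>1$. Let $B$ be the set of conjugates in $S_i$
of the commutators $[g,x]$ with $x\in S_i$. Then $|B|\ge c_i(g)$, so
$B^j=S_i$ for some $j=O(\log|S_i|/\log c_i(g))$. Two generators of $S_i$
therefore lift to elements of $L_i$ with $\nu\le2j\delta(g)$. These lifts
generate $L_i$, and so $n\le4j\delta(g)$.
\end{proof}

\begin{lemma} \label{bounded}
There is a constant $n_0$ such that $n<n_0$.
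\end{lemma}

\begin{proof}
Suppose that $n$ is large. We claim that every nonscalar $g$ has
$\delta(g)\ge n^{1/10}$, and that for each $d$ there are at most $p^{d/2}$
nonscalar elements with $\delta(g)=d$.

Put $\alpha'=\min\{1/8,\alpha/3\}$. By (i)--(iv) and \eqref{order}, we have
$|H|\le p^{O(n^{4/5}\log^2n)}$. This proves the claim for $d\ge\alpha'n$.

Now let $g$ be nonscalar with $\delta(g)=d<\alpha'n$. By
Lemma~\ref{support}(1), $g\in H_0\setminus A$. A proper subgroup of
$\PSL_2(p)$ has index at least $p$. So by Lemma~\ref{support}(2), $g$
centralizes every $S_i$ of type (i). The other $S_i$ satisfy
$\log|S_i|\le\alpha n^{9/10}$, and hence
$$
\log c_i(g)\le d/n^{1/10}\qquad\text{for all } i.
$$
Since $g\notin A$, some $c_i(g)$ is at least $2$. Thus $d\ge n^{1/10}$.

Let $S_i\cong\Alt_r$ be of type (ii), and suppose that $g$ induces a
permutation moving $y$ points. This permutation has at most $y/2$ nontrivial
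cycles, so its centralizer in the symmetric group on these points has order
at most $y^{y/2}$. Hence $c_i(g)\ge y!/(2y^{y/2})$, which gives
$y=O(d/n^{1/10})$. There are therefore at most $n^{O(d/n^{1/10})}$
possibilities for the image of $g$ in $\Aut(S_i)$. Using (iii), (iv) and
$s\le\log n$, we see that the number of possibilities for $g$ is at most
$$
(pn)^3\cdot2^{O(\log^3n)}\cdot2^{O(d\,n^{-1/10}\log^2n)}\le p^{d/2}.
$$
This proves the claim.

An element with $\delta(g)=d$ has fewer than $p^{n-d+1}$ eigenvectors in
$V$. So the number of eigenvectors of nonscalar elements is at most
$$
p^n\sum_{d\ge n^{1/10}}p^{1-d/2}<p^n/2.
$$
Thus some line has stabilizer $Z$, and $G$ is good, a contradiction.
\end{proof}

\section{Small dimensions} \label{small}

The constant $n_0$ does not depend on $p$, so we may take $p$ large in
terms of $n_0$. Let $X$ be the product of those $L_i$ with
$S_i\cong\PSL_2(p)$. By (ii), (iii), \eqref{order} and the equality
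$|\Out(\PSL_2(p))|=2$, there is a constant $c$ with
$$
|H:AX|\le c.
$$

\begin{lemma} \label{X}
$X\ne1$.
\end{lemma}

\begin{proof}
Suppose that $X=1$, and put $b=|A:Z|$. The subalgebra of $\End(V)$ spanned
by $A$ is a product of fields, so some $v\in V$ has zero annihilator in it.
The stabilizer of the line through $v$ then meets $A$ in $Z$. Hence
$m(v)/z\le c$ and $\varphi(m(v))\le c\,\varphi(z)$. On the other hand,
$$
|E_A:\QQ|\ge\varphi(|A|)/n_0\ge\varphi(z)\varphi(b)/n_0.
$$
If $b$ exceeds a suitable constant $b_0$, then $E_A$ is dense and has degree
at least $\varphi(m(v))$. In that case $G$ is good by Lemmas
\ref{multiplier} and~\ref{criterion}(b).

So $|H:Z|\le cb_0$, and the nonscalar elements of $H$ have at most $n_0cb_0$
distinct nonzero eigenspaces in all. As $p$ is large, these proper subspaces
do not cover $V$. Some line has stabilizer $Z$, and again $G$ is good.
\end{proof}

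\begin{lemma} \label{q}
There is a prime $q>p^{3/4}$ such that $f(G)<q-1$, $q$ divides $m(v)$ for
every nonzero $v\in V$, and $q$ does not divide $|H:X|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{psl2}, the fields $E_1$ and $E_{-1}$ lie in $\KK$. They are
dense, have degree at least $p^{3/4}$, and meet in $\QQ$. So $G$ satisfies
conditions (2) and (3) in the definition of a good group. Condition (1) must
therefore fail, and $p^{3/4}\le f(G)<\kappa(p)$.

It follows that $p-1$ has no divisor between $p^{1/4}$ and $p^{3/4}$. Let
$m$ be its largest divisor below $p^{1/4}$, and let $q$ be a prime dividing
$(p-1)/m$. Then $mq>p^{3/4}$. Hence $q>p^{1/2}$, and so $q>p^{3/4}$. Using
the divisor $q$ in the definition of $\kappa(p)$, we get
$f(G)<\kappa(p)\le q-1$. By Lemma~\ref{multiplier}, $(p-1)/m(v)<q$, so $q$
divides $m(v)$.

If $q$ divided $|A|$, then $E_A\cap\QQ_q$ would have degree at least
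$(q-1)/n_0$. Its compositum with $E_1$ would have degree at least
$(q-1)p^{3/4}/n_0>f(G)$, contrary to Lemma~\ref{psl2}. Since $q>c$, the last
assertion follows.
\end{proof}

The next step uses invariants of low degree. Quadratic invariants were used
for this purpose by Gow, and quartic ones in~\cite{glx}.

\begin{lemma} \label{natural}
We have $n=2$ and $X=\SL(V)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{q}, the normal subgroup $X$ contains all $q$-elements of $H$.
So for each nonzero $v$ there is $g\in X$ with $gv=\lambda v$, where
$\lambda$ has order $q$. It follows that every $X$-invariant homogeneous
polynomial function of degree $2$ or $4$ on an $X$-submodule of $V$ vanishes
identically.

The group $X$ is a central quotient of $\SL_2(p)^j$ for some $j$, and $V$ is
a semisimple $X$-module. Let $U$ be an irreducible submodule. It is a tensor
product of symmetric powers of the natural modules of the $j$ factors, of
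degrees $a_1,\dots,a_j$, where $1\le a_i\le p-1$. It carries a nondegenerate
bilinear form $B$, symmetric or alternating, that is invariant under the
algebraic group $(\SL_2)^j$. Since $B(u,u)$ vanishes, $B$ is alternating.

Let $x_+,h,x_-$ be the standard basis of the Lie algebra of the first
factor. The element $h^2+4x_+x_-$ of the symmetric square of this Lie algebra
is invariant. Hence
$$
\Theta(u)=B(hu,u)^2+4B(x_+u,u)B(x_-u,u)
$$
is an $X$-invariant quartic on $U$. Let $u=u_++u_-$ be the sum of a highest
and a lowest weight vector. Then $B(hu,u)=2a_1B(u_+,u_-)\ne0$. Since
$\Theta(u)=0$, we must have $B(x_+u,u)\ne0$. But $x_+u=x_+u_-$ has weight
$(2-a_1,-a_2,\dots,-a_j)$, and two weight vectors are orthogonal unless their
weights have sum $0$. This forces $j=1$ and $a_1=1$.

So $X\cong\SL_2(p)$, and $V$ is a sum of natural modules. On a sum of two of
them, the determinant is a nonzero invariant of degree $2$. Thus $n=2$.
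\end{proof}

To exclude this last case, we use characters of $G$ that are nontrivial
on~$M$.

\begin{proof}[Proof of Theorem~\ref{good}]
We first show that $G$ splits over $M$. The group $\GL_2(p)$ has no
nonabelian simple subgroup. By Lemma~\ref{reduction} and
Corollary~\ref{notgood}(2), the Fitting subgroup $R/M$ of $G/M$ is
nontrivial. It is a $p'$-group. Let $R_0$ be a complement to $M$ in $R$. The
subgroup $C_M(R_0)=C_M(R)$ is normal in $G$ and proper in $M$, so it is
trivial. By the Frattini argument, $G_1=N_G(R_0)$ is a complement to $M$ in
$G$.

Choose a basis of $V$, and let $v$ be its first vector. Let $I\le J$ be the
stabilizer of $v$ in $G$. Each nonzero multiple $w$ of $v$, regarded as a
character of $M$, has inertia group $I$. It extends uniquely to a linear
character $\widehat w$ of $I$ that is trivial on $I\cap G_1$.

Put $\Delta=\det(H)$. By Lemma~\ref{q}, $q$ does not divide $|\Delta|$. The
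image of $I$ in $H$ consists of the matrices
$\left(\begin{smallmatrix}1&x\\0&d\end{smallmatrix}\right)$ with $x\in\FF_p$
and $d\in\Delta$. Let $P$ be its subgroup given by $d=1$, and let $\beta_0$
be a nonprincipal linear character of $P$. Choose an irreducible character
$\beta$ of the image of $I$ lying over $\beta_0$, and inflate it to $I$. The
constituents of $\beta_P$ are the characters $\beta_0^d$ with $d\in\Delta$.
By the Clifford correspondence, $\chi=(\widehat v\beta)^G$ is irreducible.

Let $\sigma$ be an automorphism of $\QQ_{|G|}$ of order $q$ that fixes the
roots of unity of order prime to $p$. It raises $p$-th roots of unity to
some power $\lambda\in\FF_p^\times$ of order $q$. Since $q$ is prime and
$f(G)<q$, we have $\chi^\sigma=\chi$. So the Clifford correspondent of
$\chi$ over $\lambda v$ is $\widehat{\lambda v}\,\beta^\sigma$.

Now choose $g\in J\cap G_1$ acting on $V$ as
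$\mathrm{diag}(\lambda,\lambda^{-1})$. It normalizes $I$ and $I\cap G_1$, and
it carries $v$ to $\lambda v$. So the same Clifford correspondent equals
$\widehat{\lambda v}\cdot{}^g\beta$, where ${}^g\beta(y)=\beta(g^{-1}yg)$.
Hence $\beta^\sigma={}^g\beta$. On $P$, the first of these characters has the
constituent $\beta_0^\lambda$, and the second has the constituent
$\beta_0^{\lambda^{-2}}$. It follows that $\lambda^3\in\Delta$. But
$\lambda^3$ has order $q$. This contradiction proves Theorem~\ref{good}, and
with it Theorem~\ref{main}.
\end{proof}

\section{Open questions} \label{open}

Since $\kappa(7)=\kappa(13)=2$, the first bound of Theorem~\ref{main} holds
for $p=7$ and $p=13$ by \cite{glx} and~\cite{thompson}. Combining this with
Theorem~\ref{psolvable}, we see that for $p$-solvable groups it fails only
for $p=5$ and $p=11$.

\begin{question}
Do both bounds of Theorem~\ref{main} hold for all finite groups and all
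primes other than $5$ and $11$?
\end{question}

An affirmative answer would show that the cyclic composition factors of the
groups with $f(G)\le2$ are exactly those of order at most $13$.

The bound that our proof gives in Corollary~\ref{classes} is probably far
from the truth. The affine groups suggest the following.

\begin{question}
Let $G$ have a composition factor of large prime order $p$. Must $G$ have a
cyclic subgroup whose generators lie in at least $\kappa(p)$ conjugacy
classes?
\end{question}

\begin{thebibliography}{99}

\bibitem{ag} M.~Aschbacher and R.~Guralnick, \emph{Some applications of the
first cohomology group}, J. Algebra \textbf{90} (1984), 446--460.

\bibitem{cd} D.~Chillag and S.~Dolfi, \emph{Semi-rational solvable groups},
J. Group Theory \textbf{13} (2010), 535--548.

\bibitem{dl} P.~Deligne and G.~Lusztig, \emph{Representations of reductive
groups over finite fields}, Ann. of Math. \textbf{103} (1976), 103--161.

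\bibitem{fs} E.~Farias e Soares, \emph{Big primes and character values for
solvable groups}, J. Algebra \textbf{100} (1986), 305--324.

\bibitem{feitseitz} W.~Feit and G.~M.~Seitz, \emph{On finite rational groups
and related topics}, Illinois J. Math. \textbf{33} (1989), 103--131.

\bibitem{gg} D.~Goldstein and R.~M.~Guralnick, \emph{Certain subgroups of
Weyl groups are split}, arXiv:1006.0269.

\bibitem{gls} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The
classification of the finite simple groups, Number 3}, Amer. Math. Soc.,
1998.

\bibitem{gow} R.~Gow, \emph{Groups whose characters are rational-valued},
J. Algebra \textbf{40} (1976), 280--299.

\bibitem{glx} J.~Guo, Y.~Liu and H.~Xiong, \emph{Abelian composition factors
of finite rational groups}, arXiv:2610.09368.

\bibitem{hls} J.~I.~Hall, M.~W.~Liebeck and G.~M.~Seitz, \emph{Generators for
finite simple groups, with applications to linear groups}, Quart. J. Math.
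Oxford \textbf{43} (1992), 441--458.

\bibitem{isaacs} I.~M.~Isaacs, \emph{Character theory of finite groups},
Academic Press, 1976.

\bibitem{james} G.~D.~James, \emph{On the minimal dimensions of irreducible
representations of symmetric groups}, Math. Proc. Cambridge Philos. Soc.
\textbf{94} (1983), 417--424.

\bibitem{kp} L.~G.~Kov\'acs and C.~E.~Praeger, \emph{Finite permutation
groups with large abelian quotients}, Pacific J. Math. \textbf{136} (1989),
283--292.

\bibitem{lanseitz} V.~Landazuri and G.~M.~Seitz, \emph{On the minimal degrees
of projective representations of the finite Chevalley groups}, J. Algebra
\textbf{32} (1974), 418--443.

\bibitem{liesha} M.~W.~Liebeck and A.~Shalev, \emph{Diameters of finite
simple groups: sharp bounds and applications}, Ann. of Math. \textbf{154}
(2001), 383--406.

\bibitem{moreto} A.~Moret\'o, \emph{Multiplicities of fields of values of
irreducible characters of finite groups}, Proc. Amer. Math. Soc.
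\textbf{149} (2021), 4109--4116.

\bibitem{passman} D.~S.~Passman, \emph{Permutation groups}, Benjamin, 1968.

\bibitem{souza} G.~A.~L.~Souza, \emph{On groups with at most five irrational
conjugacy classes}, arXiv:2409.03539.

\bibitem{tent} J.~F.~Tent, \emph{Quadratic rational solvable groups},
J. Algebra \textbf{363} (2012), 73--82.

\bibitem{thompson} J.~G.~Thompson, \emph{Composition factors of rational
finite groups}, J. Algebra \textbf{319} (2008), 558--594.

\bibitem{tref} S.~Trefethen, \emph{Non-abelian composition factors of
$m$-rational groups}, J. Algebra \textbf{485} (2017), 288--309.

\bibitem{wagner} A.~Wagner, \emph{An observation on the degrees of projective
representations of the symmetric and alternating group over an arbitrary
field}, Arch. Math. \textbf{29} (1977), 583--589.

\end{thebibliography}

\end{document}
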